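\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\os}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
We prove that the spectra of isolated hypersurface singularities in a fixed number of variables are well-quasi-ordered by the semicontinuity relation, and that every property that is monotone for this relation is decided by a jet of bounded order. We also bound the denominators of the largest roots of the Bernstein-Sato polynomial.
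\end{abstract}

\title[Uniform finiteness for spectra and Bernstein-Sato roots]{Uniform finiteness for spectra and roots of Bernstein-Sato polynomials via Kummer covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Let $\fm$ be the maximal ideal of $\C\{x_1,\dots,x_n\}$, and let $f\in\fm^2$ be an isolated singularity, with Milnor number $\mu(f)$. The Bernstein-Sato polynomial $b_f(s)$ is the monic generator of the ideal of polynomials $b(s)$ for which $b(s)f^s\in\mathcal{D}[s]f^{s+1}$. Its roots are rational and negative \cite{Kas76}, and they are closely related to the \emph{spectrum} $\Sp(f)$, a multiset of rational numbers
$$
0<\alpha_1(f)\leq\cdots\leq\alpha_{\mu(f)}(f)<n
$$
that records the Hodge filtration and the monodromy eigenvalues of the Milnor fiber \cite{Ste77}. The number $\alpha_1(f)$ is the minimal exponent of $f$, and each spectral number smaller than $\alpha_1(f)+1$ is the negative of a root of $b_f(s)$. The number of spectral numbers in $(0,1]$ is the geometric genus \cite{Sai83}.

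Lichtin \cite{Lic89} listed candidates for the roots of $b_f(s)$ in terms of a log resolution, and Lee \cite{Lee26} showed that the resolution may be taken to be an orbifold. These lists depend on a resolution whose complexity is unbounded as $f$ varies, and one would like to know what holds uniformly in $f$. For the log canonical threshold $\min(1,\alpha_1(f))$, de Fernex, Ein, and Musta\c{t}\u{a} \cite{dFEM10} proved the ascending chain condition, and Musta\c{t}\u{a} and Nakamura \cite{MN18} showed that log canonicity is detected by jets of bounded order. For the minimal exponent, Musta\c{t}\u{a} and Popa \cite{MP20} showed that a perturbation in $\fm^M$ has an effect of at most $n/M$.

In this paper, we prove a finiteness theorem for the entire spectrum. By a \emph{window at} $a\in\R$ we mean one of the two intervals $(a,a+1]$ and $[a,a+1)$. For $W\subset\R$, let $S_W(f)$ be the number of spectral numbers of $f$ in $W$, counted with multiplicity. We write
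$$
g\preceq f\quad\text{if}\quad S_W(g)\leq S_W(f)\ \text{ for every window $W$}.
$$
By the semicontinuity theorem of Varchenko \cite{Var83} and Steenbrink \cite{Ste85}, this relation holds whenever $f$ deforms to $g$.

We first state a consequence of our main result. Recall that $f$ is determined by its $(\mu(f)+1)$-jet. In the following theorem the order of the jet does not depend on the Milnor number.

\begin{theorem}\label{determinacy}
Let $\mathcal{C}$ be a class of isolated singularities in $n$ variables such that $g\preceq f$ and $f\in\mathcal{C}$ imply $g\in\mathcal{C}$. Then there is an integer $M$ such that, for any two isolated singularities $f,g$ with $f-g\in\fm^M$, we have $f\in\mathcal{C}$ if and only if $g\in\mathcal{C}$.
\end{theorem}

For example, whether the geometric genus equals $k$ is decided by a jet whose order depends only on $n$ and $k$. The same holds for each Hodge number $\dim\gr_F^p$ of the Milnor fiber. For each real number $\beta$, it also holds for the condition that at most $k$ spectral numbers are $\leq\beta$, or $<\beta$, with an order depending on $n$, $k$, and $\beta$.

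Our main result is the following.

\begin{theorem}\label{main}
Let $f_1,f_2,\dots$ be any sequence of isolated singularities in $n$ variables. Then there are integers $i$ and $M$, and infinitely many $j$, such that
$$
f_i\preceq g\quad\text{for every isolated singularity } g\in f_j+\fm^M.
$$
In particular, $f_i\preceq f_j$ for some $i<j$, that is, $\preceq$ is a well-quasi-order.
\end{theorem}

Thus there is no infinite set of pairwise incomparable spectra in a fixed dimension. Every class $\mathcal{C}$ as in Theorem \ref{determinacy} is therefore defined by finitely many obstructions: there are $h_1,\dots,h_r$ such that $f\notin\mathcal{C}$ if and only if $h_l\preceq f$ for some $l$. Looking only at the bottom of the spectrum, we obtain the following.

\begin{corollary}\label{acc}
For all $n$ and $k$, the set of numbers $\alpha_k(f)$, where $f$ is an isolated singularity in $n$ variables with $\mu(f)\geq k$, satisfies the ascending chain condition. So does the set of minimal exponents of arbitrary singular hypersurfaces in smooth $n$-dimensional varieties.
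\end{corollary}

The analogue of Corollary \ref{acc} fails for the second largest root of $b_f(s)$ (see Remark \ref{second root}). Our method nevertheless gives an explicit estimate for the roots, in which no resolution appears. Let $\varphi$ denote Euler's function.

\begin{theorem}\label{roots}
Let $f$ be an isolated singularity in $n$ variables, and let $-\alpha$ be a root of $b_f(s)$ with denominator $e$. If $m$ and $r$ are positive integers such that $b_f(s)$ has at most $r$ distinct roots in $[-\alpha-\frac1m,0)$, then
$$
\varphi(e)\leq(10\,nmr)^{n(n+1)}.
$$
\end{theorem}

Hence, if the $r$ largest roots of $b_f(s)$ are separated from the remaining ones by more than $1/m$, then they belong to an explicit finite set that depends only on $n$, $m$, and $r$.

Let us compare our approach with that for log canonical thresholds. We borrow from de Fernex and Musta\c{t}\u{a} \cite{dFM09} and Koll\'ar \cite{Kol08} the idea of passing to a limit power series over a larger field. The proofs in \cite{Kol08} and \cite{dFEM10} then use birational geometry to compare a function with its high order perturbations. We replace this step by a study of the \emph{Kummer covers} $G(y^K,z)$ of a function $G(x,z)$, which are the simplest orbifold charts. Deforming $y^{K_1+K_2}$ to $y^{K_1}(y-s)^{K_2}$ shows that the numbers $S_W(G(y^K,z)+cy^M)$ are superadditive in $(K,M)$. Their growth rates in $K$ are therefore concave functions of $M/K$, and a concave nondecreasing function that is constant on one interval stays constant afterwards. A reciprocity law, analogous to Ehrhart reciprocity, converts this statement about growth rates into an exact statement about spectra. The limit power series is used only through its Milnor numbers.

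Several of the ingredients are classical. The comparison of $f+x^T$ with $f|_{x=0}+x^T$ is due to Loeser \cite{Loe84}, and it was combined with Kummer covers in the proof of Teissier's conjecture by Dirks and Musta\c{t}\u{a} \cite{DM23}. When $f$ has a one-dimensional singular locus and $T$ is large, the spectrum of $f+x^T$ was computed by Saito \cite{Sai91}. The polyhedral dependence of Hodge numbers of abelian covers on the character goes back to Libgober \cite{Lib02} and Budur \cite{Bud09}.

We note that our proof does not give an explicit value of $M$ in Theorem \ref{determinacy}. Apart from the last assertion of Corollary \ref{acc}, our results concern isolated singularities only.

\subsection{Outline of the paper}

Section \ref{background} collects known facts about spectra, polar curves, and periods. In Section \ref{reciprocity section} we prove the reciprocity law, and in Section \ref{concavity section} we combine it with superadditivity. In Section \ref{hyperplane section} we compare a singularity with its general hyperplane section. Theorems \ref{main} and \ref{determinacy} and Corollary \ref{acc} are proved in Section \ref{main section}, and Theorem \ref{roots} in Section \ref{roots section}. Appendix \ref{appendix} contains a lemma on Milnor numbers of formal power series.

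\subsection{Conventions}

An isolated singularity is an element of $\fm^2$ with finite Milnor number. We allow $n=0$: the zero function in no variables has Milnor number $1$ and spectrum $\{0\}$. Unions of spectra are unions of multisets. We abbreviate $S_{(-\infty,\beta]}$ to $S_{\leq\beta}$.

\section{Background}\label{background}

This section states the known results on which the proofs depend.

\subsection{The spectrum}

Let $f$ be an isolated singularity in $n\geq1$ variables, and let $H$ be the reduced cohomology in degree $n-1$ of its Milnor fiber. For $p\in\Z$ and $\gamma\in(0,1]$, the multiplicity of $p+\gamma$ in $\Sp(f)$ is the dimension of $\gr_F^{n-1-p}$ of the generalized $e^{-2\pi i\gamma}$-eigenspace of the monodromy on $H$. We refer to \cite{Ste77} and \cite{AGV88} for the following facts.

The spectrum is invariant under $\alpha\mapsto n-\alpha$. The monodromy is defined over $\Z$ and quasi-unipotent, so there are only finitely many spectra with given $n$ and $\mu$. If $g-f\in\fm^{\mu(f)+2}$, then $f$ and $g$ differ by a change of coordinates. If $x$ is a new variable, then
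\begin{equation}\label{TS}
\Sp(f+x^T)=\bigcup_{l=1}^{T-1}\big(\Sp(f)+\tfrac lT\big).
\end{equation}

\begin{theorem}[{\cite{Ste85}}]\label{semicontinuity}
Suppose that a sufficiently small deformation of an isolated singularity $f$ has singularities $g_1,\dots,g_r$ at distinct points of one fiber. Then $\sum_lS_W(g_l)\leq S_W(f)$ for every window $W$.
\end{theorem}

The theorem is usually stated for the windows $(a,a+1]$. The case of $[a,a+1)$ follows by decreasing $a$ slightly.

The integer translates of a window partition $\R$. Hence, if $g\preceq f$ and $W$ is a union of integer translates of a window, then
\begin{equation}\label{defect}
0\leq S_W(f)-S_W(g)\leq\mu(f)-\mu(g).
\end{equation}
In particular, the spectrum is locally constant in a family with constant Milnor number.

\begin{remark}\label{general}
Let $\mathcal{A}\subset\fm^2$ be an affine subspace that contains an isolated singularity. We call $g\in\mathcal{A}$ \emph{general} if its Milnor number is minimal in $\mathcal{A}$. In this case $g\preceq f$ for every isolated singularity $f\in\mathcal{A}$. Indeed, all but finitely many points of the line through $f$ and $g$ have the same Milnor number as $g$, hence the same spectrum, and Theorem \ref{semicontinuity} applies.
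\end{remark}

\subsection{Polar curves}\label{polar}

Write the coordinates as $(x,z)$ with $z=(z_2,\dots,z_n)$. For $G\in\fm^2$ and $K\geq1$, we put
$$
G_0=G(0,z)\qquad\text{and}\qquad G_K=G(y^K,z).
$$
Suppose that $G_0$ is an isolated singularity. The partial derivatives $\partial G/\partial z_j$ then define a complete intersection curve $\Gamma$. Let $\Gamma_q$ be its branches, each taken with its multiplicity, and consider the intersection numbers
$$
m_q=(\Gamma_q\cdot x)\qquad\text{and}\qquad e_q=(\Gamma_q\cdot\partial G/\partial x)\in\Z_{>0}\cup\{\infty\}.
$$
Computing Milnor numbers on $\Gamma$ gives $\mu(G_0)=\sum_qm_q$, $\mu(G)=\sum_qe_q$, and
\begin{equation}\label{mu cover}
\mu(G_K)=K\mu(G)+(K-1)\mu(G_0).
\end{equation}
In the same way, for $T\geq2$ and all but finitely many $c\in\C$, we have
\begin{equation}\label{LY}
\mu(G+cx^T)=\sum_q\min\{e_q,(T-1)m_q\},
\end{equation}
and no element of $G+x^T\C\{x\}$ has a smaller Milnor number. Thus $G+cx^T$ is general in this affine space. This applies to every $c$ that is transcendental over the field generated by the Taylor coefficients of $G$.

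\subsection{Periods}\label{periods}

This subsection is needed only in Section \ref{roots section}. Let $f$ be an isolated singularity in $n\geq2$ variables. For a holomorphic $n$-form $\eta$ and a flat family $\delta(t)$ of $(n-1)$-cycles in the Milnor fibers, there is an expansion
$$
\int_{\delta(t)}\frac{\eta}{df}=\sum_{\alpha>0}\sum_{l\geq0}a_{\alpha,l}\,t^{\alpha-1}(\log t)^l
$$
by \cite{Mal74}. We call $\alpha$ an \emph{exponent} of $\eta$ if $a_{\alpha,l}\neq0$ for some $l$ and $\delta$. The smallest exponent is the \emph{order} of $\eta$. We use the following three results.
\begin{enumerate}
\item[(P1)] If $-\alpha$ is a root of $b_f(s)/(s+1)$, then $\alpha<n$ and $\alpha$ is an exponent of some form. Conversely, if $\alpha$ is an exponent of some form, then $-\alpha+j$ is a root for some $j\in\Z_{\geq0}$ \cite{Mal75,Var82}.
\item[(P2)] The set of orders of forms is $\Sp(f)+\Z_{\geq0}$ \cite{Var82}.
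\item[(P3)] The order induces a filtration $V$ on $\Omega_f=\Omega^n/df\wedge\Omega^{n-1}$ such that $\dim\gr_V^\alpha\Omega_f$ is the multiplicity of $\alpha$ in $\Sp(f)$ \cite{SS85}, and $\fm V^\alpha\Omega_f\subset V^{>\alpha}\Omega_f$ (see \cite{JKSY22}).
\end{enumerate}

\section{Reciprocity for Kummer covers}\label{reciprocity section}

In this section, $G$ is an isolated singularity in $n\geq1$ variables such that $G_0$ is also an isolated singularity. We show that the numbers $S_W(G)$ can be recovered from the spectra of $G_K$ for large $K$.

The $K$th roots of unity act on $y$, and hence on the mixed Hodge structure of $G_K$. For $u\in\frac1K\Z\cap(0,1)$, let $\Sp_u(G)$ be the spectrum of the summand on which they act as they do on $y^{-Ku}$. Taking invariants under subgroups shows that $\Sp_u(G)$ does not depend on $K$, and that the invariant summand has spectrum $\Sp(G)$. We put
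$$
\Sp_0(G)=\Sp(G)\cup(\Sp(G_0)+1),
$$
so that
\begin{equation}\label{decomposition}
\Sp(G_K)\cup(\Sp(G_0)+1)=\bigcup_{j=0}^{K-1}\Sp_{j/K}(G).
\end{equation}
This is the spectrum of the cohomology of the Milnor fiber of $G_K$ relative to its intersection with $\{y=0\}$.

The symmetry of the spectrum comes from complex conjugation and from the logarithm of the unipotent part of the monodromy. The former inverts characters and the latter preserves them. Hence
\begin{equation}\label{twisted symmetry}
\Sp_{1-u}(G)=n-\Sp_u(G)\qquad\text{for }u\in\Q\cap(0,1).
\end{equation}

\begin{lemma}\label{step}
For each $a\in\R$, there is a right-continuous step function $\nu_a$ on $[0,1)$, with finitely many steps, such that $\nu_a(u)$ is the number of elements of $\Sp_u(G)$ in $(a,a+1]$ for all rational $u$. Moreover, a given real number belongs to $\Sp_u(G)$ for only finitely many $u$.
\end{lemma}

\begin{proof}
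If $n=1$ and $G$ has order $T$, then $\Sp_u(G)=\{(l-u)/T\mid1\leq l\leq T\}$, and the lemma is clear. Assume that $n\geq2$.

The divisor of $xG$ has simple normal crossings away from the origin. Choose a log resolution $\pi\colon Y\to(\C^n,0)$ of this divisor that is an isomorphism away from the origin and such that $\pi^{-1}(0)=\bigcup_iE_i$ is a divisor. Write
\begin{equation}\label{resolution}
\operatorname{div}(\pi^*G)=\widetilde D+\sum_ia_iE_i,\qquad\operatorname{div}(\pi^*x)=\widetilde H+\sum_ib_iE_i,
\end{equation}
and note that $a_i,b_i>0$. Let $E=\widetilde D+\widetilde H+\sum_iE_i$, and let $\Omega^q_{\mathrm{rel}}$ be the $q$th exterior power of the locally free sheaf $\Omega_Y^1(\log E)/\os_Y\,d\log\pi^*G$. For real $\gamma,u\geq0$ and for an effective divisor $Z$ supported on $\pi^{-1}(0)$, we put
$$
Z(\gamma,u)=\sum_i\lfloor\gamma a_i+ub_i\rfloor E_i\qquad\text{and}\qquad\chi_p(Z)=(-1)^p\chi\big(\Omega_{\mathrm{rel}}^{n-1-p}(-E)\otimes\os_Z\big).
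$$
We claim that for $\gamma\in(0,1]$ and $u\in\Q\cap[0,1)$, the multiplicity of $p+\gamma$ in $\Sp_u(G)$ is
\begin{equation}\label{multiplicity}
\chi_p(Z(\gamma,u))-\chi_p(Z(\gamma-\epsilon,u)),\qquad0<\epsilon\ll1.
\end{equation}

Both numbers vanish if $\gamma$ is irrational. Otherwise, choose $K$ with $Ku\in\Z$, and choose $d$ divisible by every $Ka_i$ with $d\gamma\in\Z$. Let $\rho\colon Y'\to Y$ be the normalized cover obtained by adjoining $y=x^{1/K}$ and $\tau=G^{1/d}$. Then $Y'$ is a toroidal orbifold, the divisor of $\tau$ is reduced, and $\tau\colon Y'\to\C$ is an orbifold semistable model of $G_K$. Let $H'$ and $E'$ be the reduced inverse images of $\widetilde H$ and $\sum_iE_i$.

By Steenbrink's construction (\cite[Sections 2 and 3]{Ste77}; see also \cite{Ste83}), $\gr_F^qH^k$ of the Milnor fiber of $G_K$ is the $(k-q)$th cohomology of the restriction to $E'$ of the sheaf of relative $q$-forms with log poles along $\tau=0$. The same holds for $G_0$ on $H'$. The forms whose restriction to $H'$ vanishes constitute the sheaf $\rho^*\Omega^q_{\mathrm{rel}}\otimes\mathcal{I}_{H'}$. For the relative cohomology of the two Milnor fibers, which is concentrated in degree $n-1$, we therefore have
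$$
\dim\gr_F^q=(-1)^{n-1-q}\chi\big(\Omega^q_{\mathrm{rel}}\otimes\rho_*(\mathcal{I}_{H'}/\mathcal{I}_{H'\cup E'})\big),
$$
and this equality holds character by character for the Galois group of $\rho$.

The spectral number $p+\gamma$ of $\Sp_u(G)$ corresponds to $q=n-1-p$ and to the character of $G^{-\gamma}x^{-u}$. For a meromorphic function $h$ on $Y$, the function $hG^{-\gamma}x^{-u}$ lies in $\mathcal{I}_{H'}$ if and only if $h$ has order $\geq\gamma$ along $\widetilde D$, order $>u$ along $\widetilde H$, order $\geq\gamma a_i+ub_i$ along each $E_i$, and no other poles. It lies in $\mathcal{I}_{H'\cup E'}$ if and only if, in addition, the inequalities along the $E_i$ are strict. The relevant summand of $\rho_*(\mathcal{I}_{H'}/\mathcal{I}_{H'\cup E'})$ is thus
$$
\os_Y(-E-Z(\gamma-\epsilon,u))/\os_Y(-E-Z(\gamma,u)),
$$
which proves the claim.

By \eqref{multiplicity}, the number of elements of $\Sp_u(G)$ in $(p,p+\gamma]$ is $\chi_p(Z(\gamma,u))-\chi_p(Z(0,u))$. This is a right-continuous step function of $u$, and the first assertion follows. Finally, \eqref{multiplicity} vanishes unless $\gamma a_i+ub_i\in\Z$ for some $i$. Since $b_i>0$, this gives the second assertion.
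\end{proof}

We define
$$
\Phi_a(G)=\int_0^1\nu_a(u)\,du\qquad\text{and}\qquad C_a(G_0)=S_{(a-1,a]}(G_0)+S_{[a,a+1)}(G_0).
$$

\begin{theorem}\label{reciprocity}
Let $W$ be either window at $a$, and let $W'$ be the other one.
\begin{enumerate}
\item[i)] We have $S_W(G_K)=K\Phi_a(G)+O(1)$ as $K\to\infty$.
\item[ii)] There is a sequence of integers $L\to\infty$ along which
$$
L\Phi_a(G)-S_W(G_{L-1})\longrightarrow S_{W'}(G)+C_a(G_0).
$$
One sequence can be chosen to work for any finite set of germs $G$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $a'=n-1-a$. By \eqref{twisted symmetry} and the second assertion of Lemma \ref{step}, we have $\nu_a(1-u)=\nu_{a'}(u)$ for all but finitely many $u$. Hence $\Phi_{a'}(G)=\Phi_a(G)$. The symmetry of $\Sp(G_0)$ about $(n-1)/2$ gives $C_{a'}(G_0)=C_a(G_0)$. Since $\alpha\mapsto n-\alpha$ takes $[a,a+1)$ to $(a',a'+1]$, we may assume that $W=(a,a+1]$.

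Write $\nu_a=\sum_bd_b1_{[1-b,1)}$, where $b$ runs over a finite subset of $(0,1]$. Then $\Phi_a(G)=\sum_bd_bb$, and \eqref{decomposition} gives
$$
S_W(G_K)=\sum_bd_b\lfloor Kb\rfloor-S_{(a-1,a]}(G_0).
$$
This proves i).

By Dirichlet's approximation theorem, there is a sequence $L\to\infty$ such that $Lb\in\Z$ for each rational $b$, and the distance from $Lb$ to $\Z$ tends to $0$ for each irrational $b$. We can arrange this for finitely many germs at once. Along this sequence, $Lb-\lfloor(L-1)b\rfloor\to1$ for every $b$. The limit in ii) is therefore $\sum_bd_b+S_{(a-1,a]}(G_0)$. By right continuity and the symmetry of $\Sp(G)$ and $\Sp(G_0)$, we have
$$
\sum_bd_b=\lim_{u\to1}\nu_a(u)=\nu_{a'}(0)=S_{[a,a+1)}(G)+S_{[a,a+1)}(G_0),
$$
which proves ii).
\end{proof}

\section{Superadditivity and concavity}\label{concavity section}

In this section, $G\in\fm^2$ is a germ such that $G_0$ is an isolated singularity. The singularity of $G$ itself need not be isolated. We fix $c\in\C$ transcendental over the field generated by the Taylor coefficients of $G$, and put
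$$
G_{K,M}=G(y^K,z)+cy^M\qquad\text{for }K\geq1,\ M\geq2.
$$
By Section \ref{polar}, this is an isolated singularity, and it is general in $G_K+y^M\C\{y\}$. In particular,
\begin{equation}\label{monotone}
G_{K,M}\preceq G_{K,M'}\qquad\text{for }M\leq M'.
\end{equation}

\begin{lemma}\label{superadditive}
For every window $W$, we have
$$
S_W(G_{K_1,M_1})+S_W(G_{K_2,M_2})\leq S_W(G_{K_1+K_2,M_1+M_2}).
$$
\end{lemma}

\begin{proof}
Consider the deformation
$$
G\big(y^{K_1}(y-s)^{K_2},z\big)+cy^{M_1}(y-s)^{M_2}
$$
of $G_{K_1+K_2,M_1+M_2}$. For small $s\neq0$, the zero fiber has isolated singular points at $(0,0)$ and $(s,0)$. Near the first point, $v=y(y-s)^{K_2/K_1}$ is a coordinate, and the germ belongs to $G(v^{K_1},z)+v^{M_1}\C\{v\}$. By Remark \ref{general}, it has at least $S_W(G_{K_1,M_1})$ spectral numbers in $W$. The second point is treated in the same way, and we conclude by Theorem \ref{semicontinuity}.
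\end{proof}

\begin{corollary}\label{upper bound}
Suppose that $G$ is an isolated singularity. If $W_1$ and $W_2$ are windows at $a$, not necessarily distinct, then for every $K\geq1$ we have
$$
\tfrac1KS_{W_1}(G_K)\leq\Phi_a(G)\leq S_{W_2}(G)+C_a(G_0).
$$
\end{corollary}

\begin{proof}
Taking $M_1,M_2\gg0$ in Lemma \ref{superadditive} shows that $K\mapsto S_{W_1}(G_K)$ is superadditive. The first inequality then follows from Theorem \ref{reciprocity}i). It implies that $L\Phi_a(G)-S_W(G_{L-1})\geq\Phi_a(G)$ for both windows $W$ at $a$. The second inequality now follows from Theorem \ref{reciprocity}ii).
\end{proof}

The next theorem is the main tool in the proof of Theorem \ref{main}. For a function $\psi$ of an integer $T$, we write $\Delta^2\psi(T)=\psi(T+1)-2\psi(T)+\psi(T-1)$.

\begin{theorem}\label{concavity}
For integers $T\geq2$, put $\phi_a(T)=\Phi_a(G+cx^T)$ and $\mu(T)=\mu(G+cx^T)$.
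\begin{enumerate}
\item[i)] The function $\phi_a$ is nondecreasing and concave.
\item[ii)] If $T\geq3$ and $\Delta^2\mu(T)=0$, then $\Delta^2\phi_a(T)=0$ for every $a$.
\item[iii)] If $\phi_a(T)=\phi_a(T+1)$, then $S_W(G_{K,KT'})=S_W(G_{K,KT})$ for all $T'\geq T$, all $K\geq1$, and both windows $W$ at $a$.
\end{enumerate}
\end{theorem}

\begin{proof}
For either window $W$ at $a$, Theorem \ref{reciprocity}i) gives
\begin{equation}\label{phi limit}
\phi_a(T)=\lim_{K\to\infty}\tfrac1KS_W(G_{K,KT}).
\end{equation}
Monotonicity follows from \eqref{monotone}. Concavity follows from Lemma \ref{superadditive} with $K_1=K_2=K$, $M_1=K(T-1)$, and $M_2=K(T+1)$.

By \eqref{mu cover} and \eqref{phi limit}, we have $\sum_{j\in\Z}\phi_{a+j}(T)=\mu(T)+\mu(G_0)$. Each summand is concave, so ii) follows.

Under the hypothesis of iii), part i) shows that $\phi_a(T')=\phi_a(T)$. Put $A=G_{K,KT}$ and $B=G_{K,KT'}$. Then $A_0=B_0$ and $\Phi_a(A)=K\phi_a(T)=\Phi_a(B)$. Moreover, $A_L\preceq B_L$ for every $L\geq1$ by \eqref{monotone}. If $W'$ is the other window at $a$, we get
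$$
L\Phi_a(B)-S_{W'}(B_{L-1})\leq L\Phi_a(A)-S_{W'}(A_{L-1}).
$$
Passing to the limit by Theorem \ref{reciprocity}ii) gives $S_W(B)\leq S_W(A)$. The opposite inequality holds because $A\preceq B$.
\end{proof}

\section{General hyperplane sections}\label{hyperplane section}

We next bound the spectrum of a general hyperplane section in terms of the spectrum of the singularity. The error term is independent of the singularity.

\begin{lemma}\label{section}
Let $f$ be an isolated singularity in $n\geq1$ variables. Suppose that $f_0=f|_{x=0}$ has the smallest Milnor number among the restrictions of $f$ to hyperplanes. With the notation of Section \ref{polar}, for every $T\geq2$ we have
\begin{equation}\label{inner}
\sum_q\max\{(T-1)m_q-e_q,0\}\leq(T-1)^n.
\end{equation}
Moreover, if $W$ is a union of integer translates of a window, then
\begin{equation}\label{section bound}
\sum_{l=1}^{T-1}S_{W-l/T}(f_0)\leq S_W(f)+(T-1)^n.
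\end{equation}
\end{lemma}

\begin{proof}
The case $n=1$ is immediate, so let $n\geq2$. By \eqref{LY}, the left-hand side of \eqref{inner} equals $(T-1)\mu(f_0)-\mu(f+cx^T)$ for general $c$. Let $J$ be the ideal generated by the partial derivatives of $f$, and put $\mathfrak b=\fm^{T-1}$ and $\mathfrak a=J+\mathfrak b$.

We use mixed multiplicities, for which we refer to \cite{Tei73}. Teissier showed there that $\mu(f_0)=e(J^{[n-1]},\fm)$, so that $(T-1)\mu(f_0)=e(J^{[n-1]},\mathfrak b)$. Of the partial derivatives of $f+cx^T$, there are $n-1$ in $J$ and one in $\mathfrak a$. A mixed multiplicity is the smallest colength of a system of parameters chosen from the given ideals, so $\mu(f+cx^T)\geq e(J^{[n-1]},\mathfrak a)$.

Let $D_J,D_{\mathfrak a},D_{\mathfrak b}$ be the divisors defined by the three ideals on a common log resolution. Since $\mathfrak a=J+\mathfrak b$, the divisors $D_J-D_{\mathfrak a}$ and $D_{\mathfrak b}-D_{\mathfrak a}$ have disjoint supports. Therefore
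\begin{align*}
e(J^{[n-1]},\mathfrak b)-e(J^{[n-1]},\mathfrak a)&=(-D_J)^{n-1}\cdot(D_{\mathfrak b}-D_{\mathfrak a})=(-D_{\mathfrak a})^{n-1}\cdot(D_{\mathfrak b}-D_{\mathfrak a})\\
&\leq e(\mathfrak a^{[n-1]},\mathfrak b)\leq e(\mathfrak b)=(T-1)^n,
\end{align*}
which proves \eqref{inner}.

The deformation $f(sx,z)+x^T$ shows that $f+cx^T\preceq f_0+x^T$. We have just seen that the Milnor numbers of these two germs differ by at most $(T-1)^n$. By \eqref{defect} and Remark \ref{general}, we get
$$
S_W(f_0+x^T)\leq S_W(f+cx^T)+(T-1)^n\leq S_W(f)+(T-1)^n.
$$
In view of \eqref{TS}, this is \eqref{section bound}.
\end{proof}

\section{Proof of the main theorem}\label{main section}

Let $f_1,f_2,\dots$ be a sequence as in Theorem \ref{main}. In this section, the subscript on $f$ always indexes this sequence. We fix a nonprincipal ultrafilter on $\Z_{>0}$, and say that a statement holds for \emph{almost all} $i$ if it holds on a member of the ultrafilter.

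\subsection{Truncations and their limits}

For each $i$ and each $M\geq2$, choose a general element $f_i^{[M]}$ of $f_i+\fm^M$. By semicontinuity, its Milnor number is at most that of $\sum_jx_j^M$. For $I\subset\{1,\dots,n\}$, let $\C^I$ be the corresponding coordinate subspace.

We make a linear change of coordinates for each $i$ so that, for all $M$ and $I$, the restriction $f_i^{[M]}|_{\C^I}$ has the smallest Milnor number among the restrictions of $f_i^{[M]}$ to linear subspaces of dimension $|I|$. This is possible because it imposes countably many dense open conditions. We then choose $c_1,\dots,c_n\in\C$ algebraically independent over the countable field generated by the Taylor coefficients of all the $f_i$ and $f_i^{[M]}$.

If $g$ is one of these germs, $N\in\Z_{\geq2}^n$, and $K\in\Z_{\geq1}^n$, we put
$$
g(I,N,K)=\Big(g(y_1^{K_1},\dots,y_n^{K_n})+\sum_jc_jy_j^{K_jN_j}\Big)\Big|_{\C^I}.
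$$
Let $\one=(1,\dots,1)$ and $B(N)=\prod_jN_j$. The germ $g(I,N,\one)$ is general in $g|_{\C^I}+\sum_{j\in I}\C x_j^{N_j}$, and its Milnor number is at most $B(N)$. Iterating \eqref{mu cover} gives
\begin{equation}\label{mu multi}
\mu(g(I,N,K))=\sum_{J\subset I}\ \prod_{j\in J}K_j\prod_{j\in I\setminus J}(K_j-1)\cdot\mu(g(J,N,\one)).
\end{equation}

For $j\in I$, the results of Section \ref{concavity section} apply \emph{in the $j$th variable}. Namely, $g(I,N,K)=G_{K_j,K_jN_j}$ with $c=c_j$, where $G$ is obtained by deleting the term $c_jy_j^{K_jN_j}$ and replacing $y_j^{K_j}$ by $x$. Here $G_0=g(I\setminus\{j\},N,K)$.

For fixed $N$, the collection of spectra $(\Sp(f_i(I,N,K)))_{I,K}$ takes only finitely many values as $i$ varies. To see this, prescribe Milnor numbers $\leq B(N)$ for the restrictions of a germ to all the $\C^J$. This is a constructible condition on the $(B(N)+1)$-jet of the germ, and the jets satisfying it form finitely many connected components. As in \eqref{mu multi}, every Kummer cover of every coordinate restriction has constant Milnor number, hence constant spectrum, on the set of germs with jet in a given component.

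We may thus define $S_W^I(N,K)$ as the value of $S_W(f_i(I,N,K))$ for almost all $i$. Given finitely many vectors $N$, almost all $i$ realize these values simultaneously for all $W$, $I$, and $K$. We also define $\sigma_W^I(M)\in\Z_{\geq0}\cup\{\infty\}$ as the limit of $S_W(f_i^{[M]}|_{\C^I})$ along the ultrafilter. We drop $I$ from the notation when $I=\{1,\dots,n\}$.

If $M\geq B(N)+2$, then $f_i(I,N,\one)$ and $f_i^{[M]}(I,N,\one)$ differ by a change of coordinates. By Remark \ref{general}, we obtain
\begin{equation}\label{comparison}
S_W^I(N,\one)\leq\sigma_W^I(M)\qquad\text{for }M\geq B(N)+2.
\end{equation}

Let $\K$ be the ultrapower of $\C$, which is an algebraically closed field. Let $F\in\K[[x_1,\dots,x_n]]$ be the series whose coefficients are the classes of the sequences of coefficients of the $f_i$. The number $\mu(f_i(J,N,\one))$ is the corank of a matrix whose entries are fixed integral polynomials in $c_1,\dots,c_n$ and finitely many coefficients of $f_i$. For almost all $i$, it therefore equals the number $\mu_{F|_{\K^J}}(N)$ of Lemma \ref{walls}.

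For an integer $d\geq3$, consider the region
$$
\mathcal{T}=\{N\in\R^n\mid N_n\geq d\text{ and }N_j\geq N_{j+1}^d\text{ for }j<n\}.
$$
If $d\gg0$, a given nonzero polynomial has no zero on $\mathcal{T}$, since its lexicographically leading term dominates. We fix $d$ such that this holds for the polynomials attached by Lemma \ref{walls} to all the series $F|_{\K^J}$. Together with \eqref{mu multi}, this gives the following property, in which $\mathbf e_j$ is the $j$th standard basis vector.
\begin{enumerate}
\item[($*$)] If $N\in\Z^n$ and the segment $[N-\mathbf e_j,N+\mathbf e_j]$ lies in $\mathcal{T}$, then for almost all $i$, the second difference of $\mu(f_i(I,N,K))$ with respect to $N_j$ vanishes at $N$ for all $I$ and $K$.
\end{enumerate}

Finally, fix $N^0\in\Z^n$ such that the box $\mathcal{B}=N^0+\{0,1\}^n$ lies in $\mathcal{T}$. Let $\mathcal{U}$ be the set of those $i$ for which $S_W(f_i(I,N,K))=S_W^I(N,K)$ for all $N\in\mathcal{B}$ and all $W,I,K$. It belongs to the ultrafilter. Note that neither $\mathcal{B}$ nor $\mathcal{U}$ depends on a choice of window.

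\subsection{Stable windows}

\begin{definition}
A real number $a$ is \emph{$I$-stable} if there is a window $W$ at $a$ such that, for each $K$, the number $S_W^I(N,K)$ is independent of $N\in\mathcal{B}$.
\end{definition}

\begin{lemma}\label{propagation}
If $a$ is $I$-stable, then
$$
S_W(f_i(I,N,K))=S_W^I(N^0,K)
$$
for all $i\in\mathcal{U}$, all $N\geq N^0$, all $K$, and both windows $W$ at $a$. In particular, for each $K$, the number $S_W^I(N,K)$ is bounded as a function of $N\in\Z_{\geq2}^n$. Moreover, the set of $I$-stable numbers is closed.
\end{lemma}

\begin{proof}
Fix $i\in\mathcal{U}$, and first let $W$ be the window in the definition. Let $\mathcal{B}_j$ be the set of $N\geq N^0$ such that $N_l\leq N_l^0+1$ for all $l>j$. We show by induction on $j$ that $S_W(f_i(I,N,K))$ is constant on $\mathcal{B}_j$ for each $K$. This holds for $\mathcal{B}_0=\mathcal{B}$, and the inductive step is trivial if $j\notin I$.

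If $j\in I$, fix the entries of $N\in\mathcal{B}_j$ and $K$ other than the $j$th, and work in the $j$th variable. The inductive hypothesis and \eqref{phi limit} give $\phi_a(N_j^0)=\phi_a(N_j^0+1)$. Theorem \ref{concavity}iii) shows that $S_W(f_i(I,N,K))$ is independent of $N_j\geq N_j^0$, which completes the induction.

We now have constancy for all $N\geq N^0$. Applying Theorem \ref{concavity}iii) once more in each variable gives constancy for the other window. Boundedness follows because $S_W^I(N,K)$ is nondecreasing in each $N_j$ by \eqref{monotone}.

For the last assertion, let $a_l$ be $I$-stable numbers converging strictly monotonically to $a$. For any given spectrum and $l\gg0$, the count in $(a_l,a_l+1]$ equals the count in $(a,a+1]$ if the sequence decreases, and the count in $[a,a+1)$ if it increases. Hence $a$ is $I$-stable.
\end{proof}

\begin{lemma}\label{bounded stable}
Let $W$ be a window at $a$. If $\sup_M\sigma_W^I(M)<\infty$, then $a$ is $I$-stable.
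\end{lemma}

\begin{proof}
We use induction on $|I|$, the case $I=\emptyset$ being trivial.

Let $j\in I$. By our choice of coordinates, \eqref{section bound} applies to $f_i^{[M]}|_{\C^I}$ and the hyperplane $x_j=0$. It shows that $\sigma_{W-u}^{I\setminus\{j\}}(M)$ is bounded in $M$ for every rational $u\in(0,1)$. By induction, $a-u$ is $(I\setminus\{j\})$-stable. By the last assertion of Lemma \ref{propagation}, so are $a-1$ and $a$. The same lemma then shows that, for each $K$, the quantity
$$
C^j(N,K)=S_{(a-1,a]}^{I\setminus\{j\}}(N,K)+S_{[a,a+1)}^{I\setminus\{j\}}(N,K)
$$
is bounded in $N$.

Let $K'$ be obtained from $K$ by replacing $K_j$ with $1$. Corollary \ref{upper bound} in the $j$th variable gives
\begin{equation}\label{twisted bound}
\tfrac1{K_j}S_W^I(N,K)\leq S_W^I(N,K')+C^j(N,K').
\end{equation}
By \eqref{comparison}, $S_W^I(N,\one)$ is bounded in $N$. Applying \eqref{twisted bound} to one variable at a time, we see that $S_W^I(N,K)$ is bounded in $N$ for each $K$.

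We now show by induction on $j\geq0$ that, for $N\in\mathcal{T}\cap\Z^n$, the number $S_W^I(N,K)$ depends only on $K$ and $N_{j+1},\dots,N_n$. The case $j=n$ implies the lemma. There is nothing to prove for $j=0$, and the inductive step is trivial if $j\notin I$.

Let $j\in I$. Fix $N_{j+1},\dots,N_n$ and the entries of $K$ other than $K_j$. Let $T_0$ be the smallest value of $N_j$ allowed in $\mathcal{T}$. For an integer $T\geq T_0$, put
$$
\phi(T)=\lim_{K_j\to\infty}\tfrac1{K_j}S_W^I(N,K),\qquad\text{where }N\in\mathcal{T}\cap\Z^n\text{ and }N_j=T.
$$
By induction, this does not depend on the choice of $N_1,\dots,N_{j-1}$. By \eqref{twisted bound}, the function $\phi$ is bounded.

Given $T>T_0$, choose $N_1,\dots,N_{j-1}$ so that the segment $[N-\mathbf e_j,N+\mathbf e_j]$ lies in $\mathcal{T}$. By ($*$) and Theorem \ref{concavity}ii), applied in the $j$th variable to almost all $f_i$, we have $\Delta^2\phi(T)=0$. Thus $\phi$ is affine and bounded, hence constant. By Theorem \ref{concavity}iii), $S_W^I(N,K)$ takes the same value for $N_j=T$ and $N_j=T+1$, for every $T\geq T_0$. This completes the induction.
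\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem \ref{main}]
For fixed $M$, the germs $f_j^{[M]}$ have only finitely many spectra. Hence $W\mapsto\sigma_W(M)$ is the counting function of a single spectrum, which is that of $f_j^{[M]}$ for almost all $j$. By Remark \ref{general}, $\sigma_W(M)$ is nondecreasing in $M$.

Fix $i\in\mathcal{U}$. We claim that for every window $W$ there is an $M$ such that
\begin{equation}\label{domination}
S_W(f_i)\leq\sigma_W(M).
\end{equation}
This is clear if $\sigma_W(M)$ is unbounded. Otherwise, Lemmas \ref{bounded stable} and \ref{propagation} give $S_W(f_i(N,\one))=S_W(N^0,\one)$ for all $N\geq N^0$. When all the $N_j$ are large, $f_i(N,\one)$ and $f_i$ differ by a change of coordinates. Thus $S_W(f_i)=S_W(N^0,\one)$, and the claim follows from \eqref{comparison}.

If \eqref{domination} holds for a given $M$ and both windows at $a$, then it holds for both windows at every $a'$ sufficiently close to $a$, because the two spectra being compared are finite. Only windows at points of the compact interval $[-1,n]$ matter. Hence a single $M$ works for all windows. For almost all $j$, and so for infinitely many $j$, we obtain $f_i\preceq f_j^{[M]}$. Finally, $f_j^{[M]}\preceq g$ for every isolated singularity $g\in f_j+\fm^M$ by Remark \ref{general}.
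\end{proof}

\begin{proof}[Proof of Theorem \ref{determinacy}]
If there is no such $M$, then for each $j$ there are isolated singularities $f_j\notin\mathcal{C}$ and $g_j\in\mathcal{C}$ with $f_j-g_j\in\fm^j$. Theorem \ref{main} gives $i$ and $j$ with $f_i\preceq g_j$. Hence $f_i\in\mathcal{C}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{acc}]
If $f_i\preceq f_j$, then $S_{\leq\beta}(f_i)\leq S_{\leq\beta}(f_j)$ for all $\beta$, so $\alpha_k(f_j)\leq\alpha_k(f_i)$. By Theorem \ref{main}, the sequence $\alpha_k(f_i)$ cannot be strictly increasing.

The minimal exponent of a singular hypersurface is its local minimal exponent at some singular point. Adding a general form of degree $M$ to a local equation produces an isolated singularity, and changes the local minimal exponent by at most $n/M$ \cite[Proposition 6.6]{MP20}. All minimal exponents thus lie in the closure of the set of numbers $\alpha_1(f)$. The closure of a set of real numbers satisfying the ascending chain condition also satisfies it.
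\end{proof}

\section{Estimates for the denominators of roots}\label{roots section}

We now prove Theorem \ref{roots}. If $n=1$, then $f=x^T$ in a suitable coordinate, the roots are $-l/T$ for $1\leq l\leq T$, and the hypothesis gives $T\leq mr$. We may therefore assume that $n\geq2$, and also that $\alpha\neq1$.

Choose the coordinate $x$ as in Lemma \ref{section}. We use the notation of Section \ref{polar} and \eqref{resolution} for $G=f$; in particular, $f_K$ again denotes the Kummer cover. By (P1), we can fix a form $\eta$ that has $\alpha$ as an exponent. We will follow this exponent as $\eta$ is multiplied by $x^\theta$.

\subsection{Twisted periods}

Let $X_t$ be the Milnor fiber of $f$ over $t$, taken in a neighborhood adapted to the map $(x,f)$. The function $x$ on $X_t$ has isolated critical points, which are the points of $X_t\cap\Gamma$. The branch $\Gamma_q$ accounts for $e_q+m_q$ of them, counted with multiplicity, and at these points $|x|$ is comparable to $|t|^{m_q/(e_q+m_q)}$. Up to homotopy, $X_t$ is obtained from a thin tube $U_t$ around $X_t\cap\{x=0\}$ by attaching one $(n-1)$-cell for each critical point, counted with multiplicity \cite{Le73}.

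Remove $\{x=0\}$ from the pair $(X_t,U_t)$, and pass to the infinite cyclic cover on which $\log x$ is defined. The homology of the resulting pair is a free $\C[\xi^{\pm1}]$-module of finite rank, concentrated in degree $n-1$, where $\xi$ is the deck transformation. Its specialization at $\xi=1$ is $H_{n-1}(X_t,U_t)$, which contains $H_{n-1}(X_t)$. Its specialization at a $K$th root of unity $\xi\neq1$ is the corresponding eigenspace in the homology of the Milnor fiber of $f_K$.

Choose a flat basis of this module, and extend its relative cycles radially to $\{x=0\}$. Integrating $x^\theta\eta/df$ over them gives a row vector $P(t,\theta)$, holomorphic in $\log t$ and in $\theta$ for $\operatorname{Re}\theta>-1$. It satisfies
$$
P(e^{2\pi i}t,\theta)=P(t,\theta)A(\theta),
$$
where $A(\theta)$ is the monodromy matrix evaluated at $\xi=e^{2\pi i\theta}$. Let $E_j^\circ$ be the complement in $E_j$ of the other components of $E$. A'Campo's formula with twisted coefficients (\cite{AC75}, \cite{Sab90}) reads
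\begin{equation}\label{acampo}
\det(\lambda-A(\theta))=\prod_j\big(\lambda^{a_j}-e^{2\pi ib_j\theta}\big)^{(-1)^{n-1}\chi(E_j^\circ)}.
\end{equation}
The eigenvalues of $A(\theta)$ are thus of the form $e^{2\pi i\ell(\theta)}$, where $\ell$ is a rational affine function with positive slope $b_j/a_j$. Let $\mathcal{L}$ be the set of all affine functions that arise in this way. It is finite modulo integer constants.

\begin{lemma}\label{slope denominator}
Let $R$ be a positive integer. If $\ell\in\mathcal{L}$ has slope $w\geq1/R$, then the denominator $e$ of $\ell(0)$ satisfies $\varphi(e)\leq(2R)^n$.
\end{lemma}

\begin{proof}
Factors of \eqref{acampo} with different slopes cannot cancel. The factors with $b_j/a_j=w$ therefore multiply to a polynomial in $\lambda$. At $\theta=0$, this polynomial has rational coefficients and vanishes at $e^{2\pi i\ell(0)}$, so its degree is at least $\varphi(e)$. This degree is
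$$
(-1)^{n-1}\sum_{b_j/a_j=w}a_j\chi(E_j^\circ)=\sum_{m_q/(e_q+m_q)=w}(e_q+m_q).
$$
Indeed, both sides equal $(-1)^{n-1}$ times the Euler characteristic of
$$
X_t\cap\{|t|^{w+\epsilon}\leq|x|\leq|t|^{w-\epsilon}\},\qquad0<|t|\ll\epsilon\ll1.
$$
The left-hand side computes it on the resolution, where the intersections of components contribute zero, as in \cite{AC75}. The right-hand side computes it from the critical points of the map $x$ to an annulus.

Each $q$ in the sum satisfies $e_q+m_q\leq Rm_q$, hence $e_q+m_q\leq(2R-1)m_q-e_q$. We conclude by \eqref{inner} with $T=2R$.
\end{proof}

The projections onto the generalized eigenspaces of $A(\theta)$ and the logarithm of its unipotent part are meromorphic in $\theta$. Taking Laurent expansions in $t$, we can write, for $\theta$ outside a discrete set,
$$
P(t,\theta)=\sum_{\ell\in\mathcal{L}}\sum_lP_{\ell,l}(\theta)\,t^{\ell(\theta)-1}(\log t)^l,
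$$
where the $P_{\ell,l}$ are meromorphic. We call $\ell$ \emph{active} if some $P_{\ell,l}$ is not identically zero.

\begin{lemma}\label{active}
There is an active $\ell_0$ with $\ell_0(0)=\alpha$. If $w$ is its slope and $0<\epsilon\leq1$, then
$$
(n+1)\,S_{\leq\alpha+\epsilon}(f_K)\geq\frac{K\epsilon}{w}-O(1)\qquad\text{as }K\to\infty.
$$
\end{lemma}

\begin{proof}
For $\theta$ near $0$, let $\Pi(\theta)$ be the spectral projection of $A(\theta)$ for the eigenvalues near $e^{2\pi i\alpha}$. On its image, write $A(\theta)=e^{2\pi i\Lambda(\theta)}$, where the eigenvalues of $\Lambda(\theta)$ are near $\alpha-1$. Both $\Pi$ and $\Lambda$ are holomorphic at $0$. The function $P(t,\theta)\Pi(\theta)t^{-\Lambda(\theta)}$ is single-valued in $t$, and its constant Laurent coefficient is holomorphic in $\theta$. This coefficient is nonzero at $\theta=0$, since $\alpha$ is an exponent of $\eta$. It is therefore nonzero for all small $\theta$, which proves the first assertion.

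Let $\theta>0$ be a rational number that is not an integer, and suppose that $K\theta\in\Z$. Under $x=y^K$, the form $x^\theta\eta$ becomes a holomorphic form $\eta_\theta$. Its periods with respect to $f_K$ span the same space as the entries of $P(t,\theta)$. Thus, for each active $\ell$ and for $\theta$ outside a discrete set, $\ell(\theta)$ is an exponent of $\eta_\theta$.

Exponents are positive, so $\ell(0)\geq0$ for every active $\ell$. As the slopes are positive, only finitely many active functions take a value $\leq\alpha+\epsilon$ on $[0,\infty)$. It follows that for all but finitely many rational $\theta\in[0,\epsilon/w]$, the order of $\eta_\theta$ is
$$
\min_{\ell\text{ active}}\ell(\theta)\leq\ell_0(\theta)\leq\alpha+\epsilon.
$$
This minimum is a strictly increasing function of $\theta$. Letting $\theta$ run over $\frac1K\Z$, we obtain $K\epsilon/w-O(1)$ distinct orders $\leq\alpha+\epsilon$ for $f_K$. Since $\alpha+\epsilon<n+1$, there are at most $(n+1)S_{\leq\alpha+\epsilon}(f_K)$ such orders by (P2).
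\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{roots}]
Put $T=2m$, $\beta=\alpha+1/T$, and $k=S_{\leq\alpha+1/m}(f)$. By (P1) and (P2), each spectral number $\leq\alpha+1/m$ has the form $\alpha'+j$, where $-\alpha'$ is a root in $[-\alpha-\frac1m,0)$ and $0\leq j<n$. There are thus at most $nr$ distinct such spectral numbers. By (P3), we get
$$
k\leq\dim\C\{x_1,\dots,x_n\}/\fm^{nr}\leq(nr)^n.
$$

The term $l=1$ of \eqref{section bound}, with $W=(-\infty,\alpha+\frac1m]$, gives $S_{\leq\beta}(f_0)\leq k+T^n$. Summing Corollary \ref{upper bound} over the windows $(\beta-j-1,\beta-j]$ for $j\geq0$, we obtain
$$
S_{\leq\beta}(f_K)\leq K\big(S_{\leq\beta}(f)+2S_{\leq\beta}(f_0)\big)\leq K(3k+2T^n)\leq5K(nrT)^n.
$$
We compare this with Lemma \ref{active} for $\epsilon=1/T$ and let $K\to\infty$. This gives
$$
1/w\leq5(n+1)T(nrT)^n\leq10(nrT)^{n+1}.
$$
By Lemma \ref{slope denominator}, we conclude that
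$$
\varphi(e)\leq\big(20(2nmr)^{n+1}\big)^n\leq(10\,nmr)^{n(n+1)}.\qedhere
$$
\end{proof}

\begin{remark}\label{second root}
Let $p\geq13$ be prime, and consider the plane branch parametrized by $(\tau^4,\tau^6+\tau^{p-6})$. The two rupture divisors of its minimal log resolution give the roots $-\frac5{12}$ and $-\frac{p-2}{2p}$ by \cite{Loe88}. The monodromy eigenvalues have orders $12$ and $2p$, and only the last exceptional divisor has multiplicity divisible by $2p$. Lichtin's estimate then shows that there is no other root in $(-\frac12,0)$. The negatives of the second largest roots thus form the strictly increasing sequence $\frac12-\frac1p$. This also shows that the interval $[-\alpha-\frac1m,0)$ in Theorem \ref{roots} cannot be replaced by $[-\alpha,0)$.
\end{remark}

\appendix

\section{Milnor numbers of formal power series}\label{appendix}

Let $\K$ be an algebraically closed field of characteristic zero, and let $F\in\K[[x_1,\dots,x_n]]$ have no terms of degree less than $2$. Let $c_1,\dots,c_n$ be indeterminates, and let $\K'$ be an algebraic closure of $\K(c_1,\dots,c_n)$. For $N\in\Z_{\geq2}^n$, we denote by $\mu_F(N)$ the Milnor number of $F+\sum_jc_jx_j^{N_j}$ over $\K'$. By semicontinuity, it is at most $\prod_j(N_j-1)$.

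\begin{lemma}\label{walls}
There is a nonzero polynomial $Q\in\Z[N_1,\dots,N_n]$ with the following property. If $N\in\Z_{\geq3}^n$ and $Q$ has no zero on the segment $[N-\mathbf e_j,N+\mathbf e_j]$, then
$$
\mu_F(N+\mathbf e_j)-2\mu_F(N)+\mu_F(N-\mathbf e_j)=0.
$$
\end{lemma}

\begin{proof}
It suffices to construct a polynomial for each $j$ and take the product, so let $j=1$. Fix $N_2,\dots,N_n$, and put $g_l=\partial F/\partial x_l$. Formula \eqref{LY} holds for formal power series, with the polar curve defined by
$$
g_l+N_lc_lx_l^{N_l-1}=0,\qquad2\leq l\leq n.
$$
It shows that $\mu_F$ is piecewise affine in $N_1$, with breaks only at the finite values of $1+e_q/m_q$. We will find a finite set of nonzero polynomials, independent of $N_2,\dots,N_n$, one of which vanishes at each such point $(1+e_q/m_q,N_2,\dots,N_n)$.

A branch with $e_q<\infty$ gives a local homomorphism $\psi\colon\K[[x_1,\dots,x_n]]\to\K'[[t]]$ with $\psi(x_1)\neq0$ and $\psi(g_1)\neq0$. After restricting $F$ to one of the finitely many coordinate subspaces, we may assume that $\psi(x_l)\neq0$ for all $l$. Then $\psi(g_l)\neq0$ for all $l$.

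Fix a log resolution $Y\to\Spec\K[[x_1,\dots,x_n]]$ of $\prod_lx_lg_l$ that is an isomorphism where this product is invertible \cite{Hir64}. The arc $\psi$ lifts to $Y$, with center $\zeta$ in the closed fiber. Let $z_1,\dots,z_r$ be local equations of the components of the divisor of $\prod_lx_lg_l$ that pass through $\zeta$. Let $v\in\Z_{>0}^r$ be the vector of orders of the $\psi(z_a)$. Up to units at $\zeta$, we have $g_l=z^{A_l}$ and $x_l=z^{B_l}$ for some $A_l,B_l\in\Z^r$. For $l\geq2$, the equation
$$
\psi\big(g_l/x_l^{N_l-1}\big)=-N_lc_l
$$
shows that $R_l=A_l-(N_l-1)B_l$ is orthogonal to $v$. It also shows that $c_2,\dots,c_n$ lie in the field generated over the residue field $\kappa(\zeta)$ by the constant terms of the $\psi(z^{R_l})$.

The transcendence degree of $\kappa(\zeta)$ over $\K$ is $n-\dim\os_{Y,\zeta}\leq n-r$. The constant terms are the monomials with exponents $R_l$ in the leading coefficients of the $\psi(z_a)$. They therefore add at most the rank of $(R_2,\dots,R_n)$ to the transcendence degree. Since $c_2,\dots,c_n$ are algebraically independent over $\K$, this rank is at least $r-1$.

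Hence $v$ is proportional to the nonzero vector $v'(N_2,\dots,N_n)$ of signed maximal minors of some $r-1$ of the $R_l$, where $v'=1$ if $r=1$. We have $e_q/m_q=\langle A_1,v\rangle/\langle B_1,v\rangle$. Thus the polynomial
$$
(N_1-1)\langle B_1,v'\rangle-\langle A_1,v'\rangle
$$
vanishes at the required point. It is a nonzero polynomial because $\langle B_1,v\rangle\neq0$. It depends only on the coordinate subspace, the set of components through $\zeta$, and the chosen $r-1$ indices, so only finitely many polynomials arise.
\end{proof}

\end{document}
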